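\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\ad}{\mathbb{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\res}{\mathsf{res}}
\newcommand{\pr}{\mathsf{pr}}

\begin{document}
\title[Poles of non-cuspidal Eisenstein series]{Poles of non-cuspidal Eisenstein series and the residual spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every reductive group over a number field, we describe the poles at $s>0$ of the Eisenstein series attached to a maximal parabolic subgroup and an arbitrary square-integrable automorphic form. Modulo Eisenstein series nearer to the unitary axis, each such pole is simple and has a square-integrable residue, and these residues exhaust the residual spectrum. The proof does not use Langlands' residue scheme. For unramified forms on split groups, with arbitrary cuspidal support, we show that only the simple poles of Langlands' ratio of $L$-functions contribute.
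\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $E_s$ be the Eisenstein series for $SL_2(\mathbb{Z})$ on the upper half-plane, with constant term
\[
y^{\frac{1+s}{2}}+c(s)\,y^{\frac{1-s}{2}},\qquad c(s)=\frac{\xi(s)}{\xi(1+s)},
\]
where $\xi$ is the completed zeta function. Four facts about its poles in $\re s>0$ require no knowledge of $\xi$:
\begin{enumerate}
\item[(i)] they are simple;
\item[(ii)] the residues are square-integrable;
\item[(iii)] the residues span the non-cuspidal discrete spectrum;
\item[(iv)] they are simple poles of $c(s)$.
\end{enumerate}

In higher rank, the spectral decomposition also involves Eisenstein series made from square-integrable forms that are \emph{not} cuspidal. For these, (i), (ii) and (iv) fail. Hegde \cite{H1} studied the simplest case, in which the inducing form is constant. His tables contain a pole of order five on $E_8$, and already on $GL_4$ there is a residue that is not square-integrable. The general substitute for (iii) is the residue scheme in chapter 7 of Langlands \cite{L2}. It deforms a contour in several variables and produces sums of iterated residues, many of which cancel.

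We show that (i)--(iii) hold for every reductive group and all square-integrable data, provided one works \emph{modulo Eisenstein series that are nearer to the unitary axis}. For unramified forms on split groups, (iv) then holds as well.

\subsection{Constant terms and growth}

Let $G$ be a connected reductive group over a number field $F$. We use Arthur's notation, reviewed in section \ref{sec:forms}. Let $\A$ be the space of automorphic forms on $[G]=A_G^+G(F)\backslash G(\ad)$, of all levels and $\K$-types. Let $\A_{\rm cusp}\subset\A^2$ be the cuspidal and the square-integrable forms. The constant term of $f\in\A$ along a parabolic subgroup $P$ is a finite sum
\[
f_P=\sum_{\lambda}e^{\langle\lambda,H_P\rangle}f_{P,\lambda}(H_P),
\]
where $f_{P,\lambda}$ is a polynomial on $\fa_P$ whose coefficients transform under $A_P^+$ by $e^{\rho_P}$. The $\lambda$ with $f_{P,\lambda}\neq0$ are the \emph{exponents} of $f$ along $P$. Let $C_P\subset\fa_P$ be the open positive cone. We define the \emph{growth} of $f$ by
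\begin{equation}\label{eq:kappa}
\kappa(f)=\max\ \re\langle\lambda,H\rangle ,
\end{equation}
where the maximum is over all $P\neq G$, all exponents $\lambda$ along $P$, and all unit vectors $H\in\overline{C}_P$. For a cuspform, $\kappa(f)=-\infty$. Let $\A_{\le r}$ and $\A_{<r}$ be the spaces defined by $\kappa\le r$ and $\kappa<r$. Langlands' criterion says that $\A^2=\A_{<0}$.

We make essential use of the \emph{negative} values of $\kappa$. For $r>0$, let $\R_r$ be the orthogonal complement of $\A_{<-r}$ in $\A_{\le-r}$.

\subsection{Eisenstein series made from square-integrable data}

Let $\A_P^2$ be the space induced from the square-integrable forms on the Levi subgroup $M_P$. We write $I_P(\lambda)$ for this space with the induced action at $\lambda\in\fa_{P,\CC}$. For $\varphi\in\A_P^2$, let $E(\varphi,\lambda)$ be the Eisenstein series.

For $r\ge0$, let $\E_{\le r}$ be the span of all Laurent coefficients at $z=0$ of the functions
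\[
z\mapsto E(\varphi,\lambda+z\theta),
\]
where
\[
P\neq G,\quad\varphi\in\A_P^2,\quad\theta\in C_P,\quad\re\lambda\in\overline{C}_P,\quad\|\re\lambda\|\le r .
\]
Let $\E_{<r}$ be the union of the $\E_{\le r'}$ with $r'<r$. These are the forms obtained from Eisenstein series at distance less than $r$ from the unitary axis.

For $P$ maximal, let $\omega_P$ be the unit vector in $C_P$, a multiple of the fundamental weight. At a given $r>0$, write
\begin{equation}\label{eq:laurent}
E(\varphi,s\omega_P)=\sum_{n}E_n(\varphi)\,(s-r)^n .
\end{equation}

\subsection{Main theorems}

We write $(\cdot,\cdot)$ for the Petersson product on $[G]$ and $(\cdot,\cdot)_P$ for the inner product on $\A_P^2$.

\begin{thm}\label{thm:main}
Let $G$ be a connected reductive group over a number field, and let $r>0$.
\begin{enumerate}
\item The Petersson integral converges on $\A_{<r}\times\A_{\le-r}$, and there is an orthogonal decomposition
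\[
\A_{<r}=\E_{<r}\oplus\A_{\le-r}.
\]
\item Let $P$ be maximal and $\varphi\in\A_P^2$. Then $E_n(\varphi)\in\E_{<r}$ for $n\le-2$, and there is a unique $\res_{P,r}(\varphi)\in\R_r$ with
\[
E_{-1}(\varphi)\equiv\res_{P,r}(\varphi)\pmod{\E_{<r}} .
\]
\item For $\phi\in\A_{\le-r}$, the polynomial $\phi_{P,-r\omega_P}$ is a constant in $\A_P^2$, and
\[
\bigl(\res_{P,r}(\varphi),\phi\bigr)=\bigl(\varphi,\phi_{P,-r\omega_P}\bigr)_P .
\]
The map $\res_{P,r}:I_P(r\omega_P)\to\R_r$ is an intertwining operator.
\item These maps give the whole residual spectrum:
\[
\A^2=\A_{\rm cusp}\oplus\bigoplus_{r>0}\R_r,\qquad\R_r=\sum_{P\ \mathrm{maximal}}\res_{P,r}(\A_P^2).
\]
\item The order of the pole in \eqref{eq:laurent} is bounded by a constant that depends only on $G$.
\end{enumerate}
\end{thm}

The residual spectrum is thus built one Levi subgroup at a time, by residues in a single variable. Contributions at different values of $r$ are orthogonal, so they cannot cancel.

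\begin{cor}\label{cor:irred}
Let $\Pi\subset\A^2$ be irreducible and not contained in $\A_{\rm cusp}$. There are a maximal parabolic subgroup $P$, an irreducible square-integrable automorphic representation $\sigma$ of $M_P(\ad)$, and $r>0$ with the following properties. The Eisenstein series made from $\sigma$ has a pole at $r\omega_P$, and $\Pi$ is both a quotient of $I_P(\sigma,r\omega_P)$ and a subrepresentation of $I_P(\sigma,-r\omega_P)$.
\end{cor}

Now let $G$ be split, and consider \emph{unramified}, that is $\K$-invariant, forms. Let $\sigma$ be the system of Hecke eigenvalues of an unramified eigenform in $\A_P^2$. Langlands \cite{L1} showed that the long intertwining operator acts on this form through a scalar
\[
c(\sigma,\lambda)=\prod_{\alpha}c_\alpha(\sigma,\lambda).
\]
The product is over the positive reduced roots of $P$, and $c_\alpha$ is a meromorphic function of the one variable $\langle\lambda,\alpha\rangle$. For $P$ maximal with fundamental weight $\varpi$, in the notation of \cite{H1},
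\[
c(\sigma,s\varpi)=\prod_j\frac{L(js,\sigma,r_j)}{L(1+js,\sigma,r_j)} .
\]

A \emph{cuspidal point} is a triple $x=(P,\pi,\nu)$, with $\pi$ a cuspidal system of eigenvalues on $M_P$ and $\nu\in\fa_{P,\CC}$. For an unramified form $f$, let $f_x$ be the $\pi$-component of the cuspidal projection of $f_{P,\nu}$. Let
\[
m(x)=\sum_\alpha\operatorname{ord}_\nu c_\alpha(\pi,\cdot).
\]
This is the number of \emph{zeros} minus the number of \emph{poles} of the rank-one factors at $\nu$.

\begin{thm}\label{thm:unram}
Let $G$ be split.
\begin{enumerate}
\item If $\phi\in\A^2$ is unramified and $\phi_x\neq0$, where $x=(P,\pi,\nu)$, then
\[
m(x)=\dim\fa_P+2\deg\phi_x .
\]
\end{enumerate}
Let $Q$ be maximal and let $\varphi\in\A_Q^2$ be an unramified eigenform with eigenvalues $\sigma$.
\begin{enumerate}
\setcounter{enumi}{1}
\item If $\res_{Q,r}(\varphi)\neq0$, then $c(\sigma,s\omega_Q)$ has a pole of order exactly one at $s=r$.
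\item If $E(\varphi,s\omega_Q)$ has a pole of order $k$ at $s=r$ whose leading coefficient is square-integrable, then $c(\sigma,s\omega_Q)$ has a pole of order exactly $2k-1$ there.
\end{enumerate}
\end{thm}

The cuspidal data need not be generic or tempered, and nothing is assumed about the zeros or poles of their $L$-functions.

\begin{example}
On $G_2$, one of the two unramified degenerate Eisenstein series has a double pole at $\frac12\varpi$ and the other has a simple pole there \cite{H1}. The corresponding $c$-functions have a triple and a simple pole. The first point is farther from the unitary axis by a factor of $\sqrt3$, and its whole polar part lies in $\E_{<r}$. The non-constant residual form found by Langlands comes from the second point. See section \ref{sec:comp}.
\end{example}

\begin{rem}
We do not locate the poles of maximal parabolic \emph{cuspidal} Eisenstein series, which is a problem about $L$-functions. Nor do we claim that the correction term in $\E_{<r}$ can always be avoided by a good choice of $\varphi$.
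\end{rem}

\subsection{Applications and earlier work}

\subsubsection{Spectral decomposition}
Bernstein and Lapid \cite{BL} proved meromorphic continuation without the residue scheme. Lapid \cite{La1} and Delorme \cite{De} then obtained the continuous spectrum in terms of the discrete spectra of Levi subgroups, which they take as given. The construction of the discrete spectrum itself has continued to rest on chapter 7 of \cite{L2}, and so has Franke's theorem \cite{Fr} that Eisenstein series span $\A$.

Hegde \cite{H2} proposed a program to replace that chapter, in which zeros and poles have equal standing, and worked out examples of rank two. In \cite{H3} he proved Franke's theorem directly for $SL_2(\mathbb{Z})$. Theorem \ref{thm:main} is such a replacement for all $G$, by a different route. It sharpens the theorems of Langlands and Franke, which we recover in corollary \ref{cor:LF}.

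Constructions of residual forms from square-integrable data on maximal Levi subgroups are known for $GL_n$ from the classification of M\oe glin and Waldspurger \cite{MW1}. For classical groups they are due to M\oe glin \cite{Mo}, using Arthur's classification. We know of no earlier result of this kind for general $G$.

The filtration by $\kappa\ge0$ is a case of Franke's filtration, and propositions \ref{prop:tempered} and \ref{prop:reduction} are forms of his theorems 13 and 14. We prove them here to keep the argument independent of the residue scheme. The new steps are the study of $\kappa<0$ and its duality with $\kappa>0$.

\subsubsection{Siegel--Weil identities}
Identities between Laurent coefficients of different Eisenstein series have been found group by group, for instance by Kudla and Rallis \cite{KR}, Hanzer and Mui\'c \cite{HM}, and Halawi and Segal \cite{HS}. By theorem \ref{thm:main}(2), an identity of this kind exists for every polar coefficient, except for a residue that produces new discrete spectrum.

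\subsubsection{Arthur's conjecture}
For split groups and the trivial character of a Borel subgroup, the unramified residual spectrum is indexed by distinguished nilpotent orbits. See De Martino, Heiermann and Opdam \cite{DHO}, Kazhdan and Okounkov \cite{KO1,KO2}, and Hegde \cite{H4}. From \cite{DHO,KO1} we borrow the idea of removing a non-vanishing factor from a $c$-function so that only a rational function remains.

Theorem \ref{thm:unram}(1) is a count of zeros and poles that is valid for every unramified cuspidal datum. It is a global analogue of Heiermann's condition \cite{He} on the Plancherel density at the cuspidal support of a $p$-adic discrete series. Its proof also confirms, for unramified forms, the expectation in \cite[\S3]{H1} that the poles of non-cuspidal Eisenstein series are governed by the zeros and poles attached to cuspidal data (remark \ref{rem:leading}).

\subsection{Outline of the paper}

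Sections \ref{sec:forms} and \ref{sec:eis} fix notation and state the known results that we use. Theorem \ref{thm:main} is proved in section \ref{sec:poles}, which opens with the case of $SL_3$. Theorem \ref{thm:unram} is proved in section \ref{sec:unram}. In section \ref{sec:comp} we apply the theorems to the tables of \cite{H1}.

\section{Automorphic forms and their exponents}\label{sec:forms}

\subsection{Parabolic subgroups and cones}

Fix a minimal parabolic subgroup $P_0$ with a Levi decomposition, and a maximal compact subgroup $\K\subset G(\ad)$ in good position \cite[I.1.4]{MW2}. Parabolic subgroups $P=N_P\rtimes M_P$ are standard, and $P=G$ is allowed. Maximal ones are proper.

Since all functions are invariant under $A_G^+$, we write $\fa_P$ for Arthur's $\fa_P^G$, so that $\fa_G=0$. The map $H_P:G(\ad)\to\fa_P$ is the usual one. Through $H_{P_0}$ we identify $\fa_{P_0}$ with a subspace of the Lie algebra of $G_{\rm der}(F\otimes\mathbb{R})$. The Killing form makes it Euclidean and identifies it with its dual. We extend $\langle\cdot,\cdot\rangle$ bilinearly to the complexification.

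For $P\subset Q$ there is an orthogonal decomposition $\fa_P=\fa_P^Q\oplus\fa_Q$. The cones $C_P\subset\fa_P$ and $C_P^Q\subset\fa_P^Q$ are defined by the positivity of the simple roots in $\Delta_P$ and $\Delta_P^Q$. The closure $\overline{C}_P$ is the disjoint union of the $C_Q$ with $Q\supset P$.

Let $W$ and $W_P$ be the Weyl groups of $G$ and $M_P$. The stabilizer in $W$ of any point of $C_P$ is $W_P$. Let $W(P,Q)$ be the set of $w\in W$ that have minimal length in $wW_P$ and satisfy $wM_Pw^{-1}=M_Q$.

\subsection{Exponents}

Let $\A_P$ be the space of automorphic forms on $A_G^+N_P(\ad)M_P(F)\backslash G(\ad)$. Let $\A_P^0$ be the subspace on which $A_P^+$ acts on the left by $e^{\rho_P}$, and let $\A_P^2\subset\A_P^0$ consist of the forms that are square-integrable modulo $A_P^+$. We normalize $(\cdot,\cdot)_P$ by
\[
\int_{A_G^+N_P(\ad)M_P(F)\backslash G(\ad)}h(H_P(g))\,\varphi(g)\overline{\psi(g)}\,dg=(\varphi,\psi)_P\int_{\fa_P}h(H)\,dH,
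\]
where $dH$ is Euclidean and $N_P(F)\backslash N_P(\ad)$ has volume one. As a $\K$-module, $\A_P^0$ is induced from the automorphic forms on $[M_P]$. This induction is exact, so results for $M_P$ carry over to $\A_P^0$.

Constant terms are transitive. Hence the exponents of $f$ along $P\subset Q$ are the sums $\lambda+\mu$, where $\lambda$ is an exponent along $Q$ and $\mu\in\fa^Q_{P,\CC}$ is an exponent along $P$ of a coefficient of $f_{Q,\lambda}$.

A form is determined by the cuspidal projections of its constant terms \cite[I.3]{MW2}. So every exponent is the projection of a cuspidal exponent, and $\kappa$ may be computed from the cuspidal exponents alone.

A form $\varphi\in\A_Q^0$ is \emph{tempered} if
\[
\re\langle\mu,X\rangle\le0\qquad(X\in\overline{C}{}_P^Q)
\]
for all its exponents $\mu$ along all $P\subset Q$. By Langlands' criterion \cite[I.4.11]{MW2}, it lies in $\A_Q^2$ if and only if these inequalities are strict for $X\neq0$. Equivalently, each $-\re\mu$ is a combination of the roots in $\Delta_P^Q$ with positive coefficients.

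\subsection{Blocks}\label{sub:blocks}

Let $\mathfrak{z}$ be the center of the enveloping algebra at infinity. A \emph{block} is the subspace of $\A$ with a given generalized eigencharacter of $\mathfrak{z}$ and a given irreducible $\K$-type. Every submodule of $\A$, such as $\A_{\le r}$, is the direct sum of its intersections with the blocks.

In a block the exponents lie in a finite set, so $\kappa$ takes finitely many values. The algebra $\mathfrak{z}$ acts semisimply on $\A^2$. By Harish-Chandra's finiteness theorem, each block therefore meets $\A^2$ in a finite-dimensional space. It follows that, for $r>0$,
\begin{equation}\label{eq:layers}
\A^2=\A_{\le-r}\oplus\bigoplus_{0<r'<r}\R_{r'}=\A_{\rm cusp}\oplus\bigoplus_{r'>0}\R_{r'} .
\end{equation}

\subsection{The Petersson product}

By \cite[I.4.1]{MW2}, for every $t>\kappa(f)$ we have
\[
|f(g)|\ll e^{\langle\rho_{P_0},H\rangle+t\|H\|},\qquad H=H_{P_0}(g),
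\]
on a Siegel set. Hence $(f,\phi)$ converges absolutely, and is an invariant pairing, when $\kappa(f)+\kappa(\phi)<0$.

For $H\in\fa_Q$ put
\[
f_Q[H]=\sum_\lambda e^{\langle\lambda,H\rangle}f_{Q,\lambda}(H)\ \in\A_Q^0 .
\]
Fix a sufficiently regular $T\in C_{P_0}$, with projections $T_Q\in\fa_Q$ and $T_Q^P\in\fa_Q^P$. Arthur's truncation $\Lambda^{T,Q}$ along $M_Q$ maps functions of uniform moderate growth continuously to rapidly decreasing ones, and it satisfies \cite[\S1]{Ar}
\[
f(g)=\sum_Q\sum_{\gamma\in Q(F)\backslash G(F)}\Lambda^{T,Q}f_Q(\gamma g)\,1_{T_Q+C_Q}(H_Q(\gamma g)).
\]
When $\kappa(f)+\kappa(\phi)<0$, unfolding this identity against $\phi$ gives
\begin{equation}\label{eq:JLR}
(f,\phi)=\sum_Q\int_{T_Q+C_Q}\bigl(\Lambda^{T,Q}f_Q[H],\phi_Q[H]\bigr)_Q\,dH .
\end{equation}
The right side is the regularized inner product of Jacquet, Lapid and Rogawski \cite[\S12]{JLR}; see also \cite{La1} and \cite[Theorem 4.5]{Zy}. The same formula for $M_P$ says that, for $\varphi,\psi\in\A_P^2$,
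\begin{equation}\label{eq:JLRP}
(\varphi,\psi)_P=\sum_{Q\subset P}\int_{T_Q^P+C_Q^P}\bigl(\Lambda^{T,Q}\varphi_Q[X],\psi_Q[X]\bigr)_Q\,dX .
\end{equation}

\section{Eisenstein series made from square-integrable data}\label{sec:eis}

The results quoted in this section all have proofs that avoid the residue scheme. See \cite{La2} for a survey.

\subsection{Continuation and constant terms}

For $P\subset Q$ and $\varphi\in\A_P$, let
\[
E^Q(\varphi,\lambda)(g)=\sum_{\gamma\in P(F)\backslash Q(F)}e^{\langle\lambda,H_P(\gamma g)\rangle}\varphi(\gamma g),\qquad E=E^G,
\]
and let $M(w,\lambda)$ be the standard intertwining operators. By \cite[Theorem 2.3]{BL}, both continue meromorphically, with singularities along root hyperplanes. The Eisenstein series takes values in the functions of uniform moderate growth, and $M(w,\lambda)\varphi$ stays in a finite-dimensional space. Moreover
\begin{equation}\label{eq:FE}
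E(M(w,\lambda)\varphi,w\lambda)=E(\varphi,\lambda).
\end{equation}

For any $Q$, the constant term is \cite[\S6]{BL}
\begin{equation}\label{eq:CT}
E(\varphi,\lambda)_Q=\sum_wE^Q\bigl(M(w,\lambda)\varphi_{P_w},w\lambda\bigr).
\end{equation}
Here $w$ runs over the elements of minimal length in the double cosets $W_QwW_P$, and $P_w\subset P$ has Levi subgroup $M_P\cap w^{-1}M_Qw$.

Let $\varphi\in\A_P^2$ and $\theta\in C_P$. The line $\lambda+z\theta$ meets the region where all terms of \eqref{eq:CT} converge, so we may restrict them to it:
\begin{equation}\label{eq:line}
E(\varphi,\lambda+z\theta)_Q[H]=\sum_{w,\mu}e^{\langle w(\mu+\lambda+z\theta),H\rangle}\,p_{w,\mu}(z,H).
\end{equation}
Here $\mu$ runs over the exponents of $\varphi$ along $P_w$. The function $p_{w,\mu}$ is a polynomial in $H\in\fa_Q$ of bounded degree, with coefficients meromorphic in $z$. The constant terms of the Laurent coefficients at $z=0$ are found by expanding \eqref{eq:line}. In particular, their exponents are among the projections of the $w(\mu+\lambda)$ to $\fa_{Q,\CC}$.

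\begin{lem}\label{lem:growth}
In \eqref{eq:line}, let $H\in\overline{C}_Q$ be a unit vector and put $r=\|\re\lambda\|$.
\begin{enumerate}
\item We have $\re\langle w\mu,H\rangle\le0$. If $H\in C_Q$, equality forces $P_w=P$.
\item We have $\re\langle w(\mu+\lambda),H\rangle\le r$.
\item Suppose that $\re\lambda\in C_R$ with $P\subset R\neq G$. Then equality in (2) forces $H=\re\lambda/r$, $Q\subset R$ and $w\in W_R$.
\end{enumerate}
\end{lem}

\begin{proof}
The vector $-\re\mu$ is a positive combination of the roots in $\Delta_{P_w}^P$. Each of these is the restriction to $\fa_{P_w}$ of a simple root $\alpha$ of $M_P$ that is not a root of $M_{P_w}$. Then $w\alpha$ is positive and is not a root of $M_Q$. So $\langle\alpha,w^{-1}H\rangle\ge0$, with strict inequality for $H\in C_Q$. As $w^{-1}H\in\fa_{P_w}$, this proves (1).

Part (2) follows by the Cauchy--Schwarz inequality, and equality requires $w\re\lambda=rH$. In the situation of (3), both $\re\lambda$ and $rH$ are dominant. They are therefore equal, and $w$ fixes them.
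\end{proof}

Thus $\E_{\le r}\subset\A_{\le r}$. It is a submodule, because the action on $I_P(\lambda)$ depends holomorphically on $\lambda$.

\subsection{The unitary axis}\label{sub:unitary}

For $\varphi\in\A_P^2$, the series $E(\varphi,\lambda)$ is holomorphic near $i\fa_P$. On $i\fa_P$ the operators $M(w,\lambda):\A_P^2\to\A_Q^2$, for $w\in W(P,Q)$, are holomorphic and unitary. See \cite{La1} and \cite[\S3]{La2}.

Let $f$ be tempered. Its \emph{weak constant term} $f_P^{\rm wk}$ is the part of $f_P$ with purely imaginary exponents. Suppose that the coefficients of $f_P^{\rm wk}$ lie in $\A_P^2$. Then
\[
f_P^{\rm wk}=\int_{i\fa_P}e^{\langle\lambda,H_P\rangle}D_P(d\lambda)
\]
for a unique $\A_P^2$-valued distribution $D_P$ of finite support. Delorme's adjunction formula (\cite{De}, stated as \cite[Theorem 3.2]{La2}) says that, for $\Phi\in C_c^\infty(i\fa_P)\otimes\A_P^2$,
\begin{equation}\label{eq:adj}
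\Bigl(\int_{i\fa_P}E(\Phi(\lambda),\lambda)\,d\lambda,\ f\Bigr)=\int_{i\fa_P}\bigl(\Phi(\lambda),D_P(d\lambda)\bigr)_P ,
\end{equation}
where $d\lambda$ is the measure dual to $dH$.

\section{Poles of maximal parabolic Eisenstein series}\label{sec:poles}

\subsection{The $SL_3$ example}

Let $G=SL_3$, and rescale the norm so that the fundamental weights have length one. The unit vectors in the closed positive chamber form an arc joining the two weights.

For a form with exponent $\rho$ along the Borel subgroup, the function $\langle\rho,H\rangle$ is largest at the \emph{middle} of the arc. The constant function has exponent $-\rho$, and $\langle-\rho,H\rangle$ is largest at the two \emph{ends}, where it equals $-\frac32$. Each end belongs to a maximal parabolic subgroup. The constant term of $1$ along that subgroup is square-integrable on the Levi subgroup, and the Eisenstein series made from it has a pole at $s=+\frac32$ with constant residue.

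We now show that every residual form behaves like the constant function in this example. Its slowest decay is in the direction of a maximal parabolic subgroup, and the coefficient there is square-integrable. The Eisenstein series made from that coefficient must have a pole at the point where it stops being integrable against the form.

\subsection{Extremal exponents}

Let $f$ be non-cuspidal. An exponent $\lambda$ along $Q$ is \emph{extremal} if $\re\langle\lambda,H\rangle=\kappa(f)$ for some unit vector $H$ in the \emph{open} cone $C_Q$. Extremal exponents exist: if the maximum in \eqref{eq:kappa} is attained at $H\in C_Q\subset\overline{C}_P$, project the exponent from $\fa_{P,\CC}$ to $\fa_{Q,\CC}$.

\begin{prop}\label{prop:extremal}
Let $\kappa=\kappa(f)$ and let $\lambda,Q,H$ be as above. Then $\re\lambda=\kappa H$, and the coefficients of $f_{Q,\lambda}$ are tempered.

If $\kappa<0$, then $Q$ is maximal, $\lambda=\kappa\,\omega_Q$, and $f_{Q,\lambda}$ is a constant in $\A_Q^2$.
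\end{prop}

\begin{proof}
\textbf{Step 1:} The exponents of the coefficients. Let $\mu$ be an exponent along $P\subset Q$ of a coefficient of $f_{Q,\lambda}$. Let $X\in\overline{C}{}_P^Q+\fa_Q$ be orthogonal to $H$. For small $\epsilon>0$ the vector $H+\epsilon X$ lies in $\overline{C}_P$. Since $\lambda+\mu$ is an exponent of $f$, the definition of $\kappa$ gives
\[
\kappa+\epsilon\re\langle\lambda+\mu,X\rangle\le\kappa\sqrt{1+\epsilon^2\|X\|^2}.
\]
Hence $\re\langle\lambda+\mu,X\rangle\le0$. If $\kappa<0$ and $X\neq0$, this inequality is \emph{strict}.

Apply this first to $\pm X\in\fa_Q$. We find that $\re\lambda$ is a multiple of $H$, so it equals $\kappa H$. If $\kappa<0$, we find that $\fa_Q$ contains no non-zero vector orthogonal to $H$, so $Q$ is maximal.

Next apply it to $X\in\overline{C}{}_P^Q$. We find that the coefficients are tempered, and that they lie in $\A_Q^2$ if $\kappa<0$.

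\textbf{Step 2:} Reality, and absence of logarithms, for $\kappa<0$. Let $\Omega$ be the Casimir operator of the derived Lie algebra. It is symmetric on $\A^2$ and on $\A_Q^2=I_Q(0)$, so it is diagonalizable on both, with real eigenvalues. The eigencomponents of $f$ lie in $\A_{\le\kappa}$. We may therefore assume that $f$ is an eigenvector.

Put $t=\langle\omega_Q,H_Q\rangle$. For $\psi\in\A_Q^0$, the Harish-Chandra homomorphism to $M_Q$ gives
\[
\Omega\bigl(h(t)\psi\bigr)=h''(t)\psi+h(t)\,\Omega\psi .
\]
Let $\lambda=s\omega_Q$ and write $e^{st}f_{Q,\lambda}=\sum_ih_i(t)\psi_i$, with linearly independent eigenvectors $\psi_i\in\A_Q^2$ and $h_i\neq0$. Then $h_i''$ is a real multiple of $h_i$. But $h_i$ is $e^{st}$ times a polynomial, and $\re s=\kappa\neq0$. So $s$ is real and the polynomial is constant.
\end{proof}

For $r>0$ and $P$ maximal, we obtain an intertwining operator
\[
\beta_P:\A_{\le-r}\to I_P(-r\omega_P),\qquad\beta_P\phi=\phi_{P,-r\omega_P} .
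\]
The part of $\phi_P$ whose exponents have real part $-r\omega_P$ is exactly $e^{-r\langle\omega_P,H_P\rangle}\beta_P\phi$, and
\begin{equation}\label{eq:kernel}
\bigcap_{P\ \rm maximal}\ker\beta_P=\A_{<-r}.
\end{equation}

\subsection{Pairing with Laurent coefficients}

\begin{prop}\label{prop:pairing}
Let $r>0$ and $\phi\in\A_{\le-r}$.
\begin{enumerate}
\item The form $\phi$ is orthogonal to $\E_{<r}$.
\item Let $P$ be maximal, $\varphi\in\A_P^2$ and $n<0$. Then $E_n(\varphi)\in\A_{<r}$, and
\[
\bigl(E_n(\varphi),\phi\bigr)=
\begin{cases}
(\varphi,\beta_P\phi)_P&n=-1,\\
0&n\le-2 .
\end{cases}
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $f(z)=E(\varphi,\lambda+z\theta)=\sum_nf_nz^n$. For (1) we have $\|\re\lambda\|<r$. For (2) we take $\lambda=r\omega_P$ and $\theta=\omega_P$.

\textbf{Step 1:} An identity in $z$. Consider the non-empty strip on which $\|\re(\lambda+z\theta)\|<r$. Away from the poles, $(f(z),\phi)$ converges there by lemma \ref{lem:growth}. We may assume that $\varphi$ has an infinitesimal character on $M_P$. The infinitesimal character of $f(z)$ then takes any given value for only finitely many $z$. So $(f(z),\phi)=0$ for generic $z$ in the strip.

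Insert \eqref{eq:line} in \eqref{eq:JLR}. We get $0=\sum J(z)$, with one term
\[
J(z)=\int_{T_Q+C_Q}e^{\langle w(\mu+\lambda+z\theta)+\overline{\mu'},H\rangle}\bigl(\Lambda^{T,Q}p_{w,\mu}(z,H),\phi_{Q,\mu'}(H)\bigr)_Q\,dH
\]
for each $Q$, $w$, $\mu$ and each exponent $\mu'$ of $\phi$ along $Q$. Each $J$ is the integral of an exponential polynomial over a simplicial cone, so it continues meromorphically to $\CC$. The identity $\sum J=0$ persists.

Call a term \emph{ordinary} if the real part of its exponent at $z=0$ is negative on $\overline{C}_Q-\{0\}$, and \emph{critical} otherwise. An ordinary term can be expanded at $z=0$ under the integral sign. In case (1) all terms are ordinary. By \eqref{eq:JLR}, the coefficient of $z^n$ in $\sum J$ is then $(f_n,\phi)$. This proves (1).

\textbf{Step 2:} The ordinary terms in case (2). By lemma \ref{lem:growth}(3) with $R=P$, the equality $\re\langle w(\mu+\lambda),H\rangle=r$ requires
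\[
H=\omega_P,\qquad Q\subset P,\qquad w=1 .
\]
For $Q\subset P$, the terms of \eqref{eq:line} with $w=1$ add up to $e^{(r+z)\langle\omega_P,H\rangle}\varphi_Q[H]$. They are holomorphic in $z$, so they do not contribute to $f_n$ for $n<0$. Therefore $f_n\in\A_{<r}$ for $n<0$, and $(f_n,\phi)$ is the coefficient of $z^n$ in the sum of the ordinary terms.

\textbf{Step 3:} The critical terms. These are the terms with $Q\subset P$, $w=1$ and $\re\langle\mu',\omega_P\rangle=-r$. Write $H=X+t\omega_P$ with $X\in\fa_Q^P$. The condition $H\in T_Q+C_Q$ becomes
\[
X\in T_Q^P+C_Q^P,\qquad t>\ell_Q(X),
\]
for an affine function $\ell_Q$. By proposition \ref{prop:extremal}, the critical integrands for a given $Q$ add up to
\[
e^{zt}\bigl(\Lambda^{T,Q}\varphi_Q[X],(\beta_P\phi)_Q[X]\bigr)_Q .
\]
Integrate over $t$, for small $z$ with $\re z<0$. The sum of all critical terms is
\[
-\frac1z\sum_{Q\subset P}\int_{T_Q^P+C_Q^P}e^{z\ell_Q(X)}\bigl(\Lambda^{T,Q}\varphi_Q[X],(\beta_P\phi)_Q[X]\bigr)_Q\,dX .
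\]
Both $\varphi$ and $\beta_P\phi$ lie in $\A_P^2$, so the inner product decays exponentially in $X$. The sum of integrals is thus holomorphic near $z=0$, and by \eqref{eq:JLRP} its value there is $(\varphi,\beta_P\phi)_P$. Comparing polar parts in $\sum J=0$ proves (2).
\end{proof}

\subsection{Reduction to square-integrable forms}

The next two propositions are due to Franke \cite{Fr}.

\begin{prop}\label{prop:tempered}
Every tempered form is the sum of a square-integrable form and finitely many derivatives, at points of $i\fa_P$, of series $E(\varphi,\lambda)$ with $P\neq G$ and $\varphi\in\A_P^2$. In particular $\A_{\le0}=\E_{\le0}+\A^2$.
\end{prop}

\begin{proof}
The powers $\partial_\theta^n$ with $\theta\in C_P$ span the differential operators with constant coefficients on $\fa_P$. So every derivative is a combination of Taylor coefficients along lines $\lambda+z\theta$, and the second assertion follows from the first.

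Let $f\neq0$ be tempered, and let $k$ be the largest value of $\dim\fa_P$ for which $f_P^{\rm wk}\neq0$. We use induction on $k$. A linear form that is non-positive on $C_Q$ and vanishes at a point of $C_Q$ is zero. Hence a tempered form with no imaginary exponent along any proper parabolic subgroup is square-integrable. This settles $k=0$.

Let $\dim\fa_P=k>0$. For $Q\subset P$, every vector in $\overline{C}{}_Q^P$ is the projection of a vector in $\overline{C}_Q$, so the coefficients of $f_P^{\rm wk}$ are tempered. By the choice of $k$ they have no imaginary exponents along $Q\subsetneq P$. They therefore lie in $\A_P^2$, and the distribution $D_P$ of \ref{sub:unitary} is defined.

Let $w\in W(P,Q)$. By \eqref{eq:FE}, the left side of \eqref{eq:adj} is unchanged when $\Phi$ is replaced by the function $w\lambda\mapsto M(w,\lambda)\Phi(\lambda)$. Since $M(w,\lambda)$ is unitary, we get
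\begin{equation}\label{eq:MS}
D_Q=w_*\bigl(M(w,\cdot)D_P\bigr).
\end{equation}
Put $n(P)=\sum_Q|W(P,Q)|$ and
\[
e=\sum_{\dim\fa_P=k}\frac1{n(P)}\int_{i\fa_P}E\bigl(D_P(d\lambda),\lambda\bigr).
\]
By lemma \ref{lem:growth}(1), only the $w$ with $wM_Pw^{-1}\subset M_Q$ in \eqref{eq:CT} contribute to $e_Q^{\rm wk}$. There are none if $\dim\fa_Q>k$. If $\dim\fa_Q=k$, they form the set $W(P,Q)$, and \eqref{eq:MS} gives $e_Q^{\rm wk}=f_Q^{\rm wk}$. The induction hypothesis applies to $f-e$.
\end{proof}

\begin{prop}\label{prop:reduction}
For $r>0$ we have $\A_{<r}=\E_{<r}+\A^2$.
\end{prop}

\begin{proof}
We show that $\A_{\le\kappa}=\E_{\le\kappa}+\A_{<\kappa}$ for every $\kappa>0$. This suffices, by proposition \ref{prop:tempered}, because the growth takes finitely many values in a block.

Let $\kappa(f)=\kappa$ and let $\lambda$ be an extremal exponent along $Q$. By proposition \ref{prop:extremal}, $\re\lambda$ lies in $C_Q$ and has length $\kappa$, and the coefficients of $f_{Q,\lambda}$ are tempered. Apply proposition \ref{prop:tempered} for $M_Q$ to these coefficients. Polynomials in $H_Q$ are obtained by differentiating along $\fa_Q$. So $e^{\langle\lambda,H_Q\rangle}f_{Q,\lambda}$ is a finite sum of Taylor coefficients of functions
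\[
z\mapsto E^Q(\varphi,\lambda'+z\theta),\qquad P\subset Q,\quad\varphi\in\A_P^2,\quad\lambda'\in\lambda+i\fa_P^Q,\quad\theta\in C_P .
\]

Let $e\in\E_{\le\kappa}$ be the same sum of Laurent coefficients, with $E$ in place of $E^Q$. By lemma \ref{lem:growth}(3), the extremal exponents of $e$ lie along $Q$ and come from $w=1$ in \eqref{eq:CT}. That term is $E^Q(\varphi,\lambda'+z\theta)$. So $\lambda$ is the only extremal exponent of $e$, and $e_{Q,\lambda}=f_{Q,\lambda}$. Subtracting one such $e$ for each extremal exponent of $f$ leaves an element of $\A_{<\kappa}$.
\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of theorem \ref{thm:main}]
\textbf{Step 1:} The maps $\res_{P,r}$. By invariance, a form in $\A_{<r}$ that belongs to one block is orthogonal to the forms of $\A_{\le-r}$ in all other blocks. By \ref{sub:blocks}, there is then a unique linear map
\[
\pr_r:\A_{<r}\to\A_{\le-r},\qquad(\pr_rf,\phi)=(f,\phi)\quad\text{for all }\phi\in\A_{\le-r},
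\]
and it preserves blocks. Define
\[
\res_{P,r}(\varphi)=\pr_rE_{-1}(\varphi).
\]
By proposition \ref{prop:pairing}, $\res_{P,r}$ is the adjoint of $\beta_P$. The pairing of $I_P(r\omega_P)$ with $I_P(-r\omega_P)$ is invariant, so $\res_{P,r}$ is an intertwining operator. This proves (3).

The sum of the images of the $\res_{P,r}$ is a submodule of $\A_{\le-r}$. By \eqref{eq:kernel}, its orthogonal complement is $\A_{<-r}$. The blocks of $\A^2$ are finite-dimensional, so this sum equals $\R_r$. With \eqref{eq:layers}, this proves (4).

\textbf{Step 2:} The decomposition. Fix a block and intersect all spaces with it. Suppose that $\R_{r'}\subset\E_{\le r'}$ for all $r'<r$. Proposition \ref{prop:reduction} and \eqref{eq:layers} give
\[
\A_{<r}=\E_{<r}+\A_{\le-r}.
\]
The summands are orthogonal by proposition \ref{prop:pairing}(1). So the sum is direct and $\ker\pr_r=\E_{<r}$. It follows that
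\[
\res_{P,r}(\varphi)\in E_{-1}(\varphi)+\E_{<r}\subset\E_{\le r},
\]
and hence $\R_r\subset\E_{\le r}$ by step 1.

Only finitely many $\R_r$ are non-zero in the block, so by induction these conclusions hold for every $r$. This proves (1). For $n\le-2$, proposition \ref{prop:pairing}(2) gives $\pr_rE_n(\varphi)=0$, and (2) follows.

\textbf{Step 3:} The order of the pole. Let $\mathfrak{h}\supset\fa_{P_0}$ be a Cartan subalgebra of the complexified Lie algebra of $G_{\rm der}(F\otimes\mathbb{R})$, with Weyl group $W_\CC$. We identify $\mathfrak{h}$ with its dual, and take real parts with respect to the real span of the roots. Each $\A_Q^2$ is spanned by forms $\varphi$ with an infinitesimal character $\eta\perp\fa_Q$. A $W_\CC$-invariant polynomial $p$, viewed in $\mathfrak{z}$, acts on $E(\varphi,\lambda)$ by $p(\eta+\lambda)$.

Take such a $\varphi\in\A_P^2$. Put $\Lambda=\eta+r\omega_P$ and let $S$ be its stabilizer in $W_\CC$. By (2), each polar coefficient $E_n(\varphi)$ is the sum of a square-integrable form with infinitesimal character $\Lambda$ and of Laurent coefficients of series $E(\varphi',\lambda'+z\theta')$, where $\varphi'\in\A_Q^2$ and
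\[
\|\re\lambda'\|<r,\qquad v(\eta'+\lambda')=\Lambda\quad\text{for some }v\in W_\CC .
\]
The projection of $\re\Lambda$ to $v\fa_Q$ has length less than $r$. On the other hand $\langle\re\Lambda,u\omega_P\rangle=r$ for all $u\in S$. So $v\fa_Q$ does not meet the orbit $S\omega_P$.

Let $\mathcal{V}$ be the set of all subspaces of the form $v\fa_Q$, including $0$, that do not meet $S\omega_P$. For each $V\in\mathcal{V}$, choose a linear form $l_V$ that vanishes on $V$ and at no point of $S\omega_P$. The polynomial
\[
q(y)=\prod_{V\in\mathcal{V}}\prod_{u\in S}l_V(uy)
\]
is $S$-invariant and homogeneous, and its degree $N$ is bounded in terms of $G$. Since $q$ is $S$-invariant, there is a $W_\CC$-invariant $p$ such that $p(\Lambda+y)$ agrees with $q(y)$ to any prescribed order at $y=0$.

If this order is large, $p$ kills all the polar coefficients $E_n(\varphi)$, because $q$ vanishes on each $V\in\mathcal{V}$. So $p(\Lambda+z\omega_P)\,E(\varphi,(r+z)\omega_P)$ is holomorphic at $z=0$. As $q(\omega_P)\neq0$, the first factor vanishes to order exactly $N$. This proves (5).
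\end{proof}

\begin{proof}[Proof of corollary \ref{cor:irred}]
The spaces $\A_{\le-r}$ are submodules, so all non-zero vectors of $\Pi$ have the same growth $-r$. By \eqref{eq:kernel}, some $\beta_P$ is non-zero on $\Pi$. The space $\A_P^2$ is an orthogonal sum of spaces induced from irreducible $\sigma$. Projecting to a suitable one embeds $\Pi$ in $I_P(\sigma,-r\omega_P)$. By theorem \ref{thm:main}(3), the map $\res_{P,r}$ followed by the orthogonal projection to $\Pi$ is then non-zero on $I_P(\sigma,r\omega_P)$.
\end{proof}

We record how the classical theorems follow. A \emph{Laurent coefficient of a cuspidal Eisenstein series} means a Taylor coefficient of $q(\lambda)E(\psi,\lambda)$ at some point. Here $\psi\in\A_P^2$ is cuspidal, $P=G$ is allowed, and $q$ is a product of affine functions that removes the poles through that point.

\begin{cor}[Langlands, Franke]\label{cor:LF}
The Laurent coefficients of cuspidal Eisenstein series span $\A$, and in particular their span contains $\A^2$.
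\end{cor}

\begin{proof}
By theorem \ref{thm:main}, $\A=\A_{\rm cusp}\oplus\bigcup_r\E_{\le r}$. By induction on the rank, we need only treat $E(\varphi,\lambda+z\theta)$ for
\[
\varphi=D_y\bigl(q(y)E^Q(\psi,\mu+y)\bigr)\big|_{y=0},\qquad y\in\fa^Q_{P,\CC},
\]
with $\psi$ cuspidal and $D_y$ a differential operator. For $\re z\gg0$, the function $q(y)E(\psi,\mu+y+\lambda+z\theta)$ is holomorphic near $y=0$, and applying $D_y$ to it gives $E(\varphi,\lambda+z\theta)$. So near $(y,z)=0$ this function is $h/q'$, where $q'$ is a product of linear forms that all involve $z$, and the Taylor coefficients of $h$ lie in the required span. Apply $D_y$ and expand in $z$.
\end{proof}

\section{Unramified forms on split groups}\label{sec:unram}

In this section $G$ is split and $\K$ is the standard maximal compact subgroup, so that $W$ has representatives in $G(F)\cap\K$. All forms are $\K$-invariant, and we intersect all spaces with the $\K$-invariants. Each $\A_P^2$ is then an orthogonal sum of eigenspaces of the spherical Hecke algebra of $M_P(\ad)$.

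We define a grading on $\A$ and show that $\A^2$ lies in degree zero.

\subsection{The $c$-functions}

Let $\varphi\in\A_P^2$ have eigenvalues $\sigma$. For $w\in W(P,P')$, let $w\varphi\in\A_{P'}^2$ be the form obtained by transport from $M_P$ to $M_{P'}$. Langlands' computation \cite{L1} is local, so it applies whether or not $\varphi$ is cuspidal. It gives
\begin{equation}\label{eq:GK}
M(w,\lambda)\varphi=c(w,\sigma,\lambda)\,w\varphi,\qquad c(w,\sigma,\lambda)=\prod_{\alpha>0,\ w\alpha<0}c_\alpha(\sigma,\lambda).
\end{equation}
For the longest such element $w_P$, this scalar is $c(\sigma,\lambda)$.

If $w\alpha>0$, then $c_{w\alpha}(w\sigma,w\lambda)=c_\alpha(\sigma,\lambda)$. If $w\alpha<0$, the rank-one functional equation gives $c_{-w\alpha}(w\sigma,w\lambda)=c_\alpha(\sigma,\lambda)^{-1}$. These relations and unitarity give
\begin{equation}\label{eq:c}
c(w,\sigma,\lambda)^2=\frac{c(\sigma,\lambda)}{c(w\sigma,w\lambda)},\qquad c(\sigma,\lambda)\,\overline{c(\sigma,-\overline{\lambda})}=1 .
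\end{equation}

\subsection{Weights}

At a cuspidal point $x=(P,\pi,\nu)$ there is a unique factorization
\[
c(\pi,\nu+y)=h_x(y)\,u_x(y)^2 .
\]
Here $h_x$ is a constant times a product of integer powers of the linear forms $\langle y,\alpha\rangle$, and $u_x$ is holomorphic near $0$ with $u_x(0)=1$. The degree of $h_x$ is $m(x)$. By \eqref{eq:c},
\begin{equation}\label{eq:gauge}
c(w,\pi,\nu+y)=h_{w,x}(y)\,\frac{u_x(y)}{u_{wx}(wy)},\qquad\deg h_{w,x}=\frac{m(x)-m(wx)}2,
\end{equation}
where $wx=(P',w\pi,w\nu)$ and $h_{w,x}$ is the product of the leading terms of the factors of $c(w,\pi,\cdot)$.

A power series $u(y)$ acts on polynomials in $H$ as the differential operator $u(\partial)$ characterized by $u(\partial)e^{\langle y,H\rangle}=u(y)e^{\langle y,H\rangle}$. We say that $f\in\A$ has \emph{weight} $k$ if, for every $x=(P,\pi,\nu)$ with $f_x\neq0$, the polynomial $u_x(\partial)f_x$ is homogeneous and
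\begin{equation}\label{eq:weight}
k=2\deg f_x-m(x)+\dim\fa_P .
\end{equation}
The operator $u_x(\partial)$ is invertible and preserves degrees. So non-zero forms of distinct weights are linearly independent. Cuspforms have weight zero. The same definition applies to forms on a Levi subgroup $M_Q$, using only the roots of $M_Q$ and with $\fa_P^Q$ in place of $\fa_P$.

\begin{lem}\label{lem:weight}
Let $Q\neq G$, and let $\varphi\in\A_Q^2$ be an eigenform with eigenvalues $\sigma$ that has weight zero on $M_Q$. Let $\lambda\in\fa_{Q,\CC}$ and $\theta\in C_Q$, and write
\[
c(\sigma,\lambda+z\theta)=a\,z^m\,u(z)^2,\qquad a\neq0,\quad u(0)=1 .
\]
\begin{enumerate}
\item If the component of $\varphi$ at a cuspidal point $(P,\pi,\mu)$ of $M_Q$ is non-zero of degree $d$, then $x=(P,\pi,\mu+\lambda)$ satisfies
\[
m(x)=2d+\dim\fa_P^Q+m .
\]
\item The coefficient of $z^n$ in $u(z)^{-1}E(\varphi,\lambda+z\theta)$ has weight $2n-m+\dim\fa_Q$.
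\end{enumerate}
\end{lem}

\begin{proof}
Let $p$ be the component in (1), and put $\nu=\mu+\lambda$. Separate the roots of $M_Q$ from those of $N_Q$, and write
\[
h_x=h^Mh^N,\qquad u_x=u^Mu^N .
\]
The factors $h^M$ and $u^M$ are invariant under translation by $\fa_Q$. By hypothesis, $u^M(\partial)p$ is homogeneous of degree $d$, and $\deg h^M=2d+\dim\fa_P^Q$.

Let $w\in W(P,P')$ have minimal length in $wW_Q$. Then $c(w,\pi,\cdot)$ involves only roots of $N_Q$, so it is holomorphic at $\nu+z\theta$ for generic $z$. Differentiating \eqref{eq:GK}, we see that the intertwining integral for $w$ sends $e^{\langle\nu+z\theta,H\rangle}p$ to
\begin{equation}\label{eq:Mp}
w\Bigl[e^{\langle\nu+z\theta,H\rangle}\,c(w,\pi,\nu+z\theta+\partial)\,p\Bigr].
\end{equation}

\textbf{Step 1:} The factor $u^N$ acts as a scalar. The operator $M(w_Q,\lambda+z\theta)$ commutes with constant terms and cuspidal projections. Compare \eqref{eq:GK} for $\varphi$ with \eqref{eq:Mp} for $w=w_Q$. We get
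\[
h^N(z\theta+\partial)\,u^N(z\theta+\partial)^2=a\,z^m\,u(z)^2
\]
as Laurent series in $z$ over the local Artin ring $B=\CC[\partial]/\operatorname{Ann}(p)$. Reducing modulo the maximal ideal of $B$ gives $h^N(z\theta)=az^m$. This proves (1). It also gives
\[
\frac{h^N(z\theta+\partial)}{h^N(z\theta)}=\Bigl(\frac{u(z)}{u^N(z\theta+\partial)}\Bigr)^2 .
\]
The left side is a polynomial in $1/z$ with constant term $1$. The right side is a power series in $z$. So both equal $1$. The fraction being squared is congruent to $1$ modulo the maximal ideal of $B[[z]]$, and therefore
\begin{equation}\label{eq:scalar}
u^N(z\theta+\partial)\,p=u(z)\,p .
\end{equation}

\textbf{Step 2:} Homogeneity. Eisenstein series induced from proper parabolic subgroups have zero cuspidal projection. So, by \eqref{eq:CT}, the cuspidal projections of the constant terms of $E(\varphi,\lambda+z\theta)$ are sums of the expressions \eqref{eq:Mp}, over all $(P,\pi,\mu)$ and $w$ as above. When expanded at $z=0$, the expression \eqref{eq:Mp} contributes to the cuspidal point $wx$.

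Remove the factor $e^{\langle\nu,H\rangle}$, divide by $u(z)$, and apply $u_{wx}(\partial)$. By \eqref{eq:gauge} and \eqref{eq:scalar}, the result is
\begin{equation}\label{eq:model}
w\Bigl[e^{z\langle\theta,H\rangle}\,h_{w,x}(z\theta+\partial)\,u^M(\partial)p\Bigr].
\end{equation}
The coefficient of $z^n$ in \eqref{eq:model} is homogeneous in $H$ of degree $d+n-\deg h_{w,x}$. By \eqref{eq:gauge} and (1),
\begin{align*}
2(d+n-\deg h_{w,x})-m(wx)+\dim\fa_P&=2d+2n-m(x)+\dim\fa_P\\
&=2n-m+\dim\fa_Q .
\end{align*}
This does not depend on $(P,\pi,\mu)$ or $w$, which proves (2).
\end{proof}

\subsection{Square-integrable forms have weight zero}

\begin{proof}[Proof of theorem \ref{thm:unram}]
We prove, by induction on the semisimple rank, that every element of $\A^2$ has weight zero. Assume this for all proper Levi subgroups.

\textbf{Step 1:} The projection $\pr_r$ preserves weights. Multiplication by $u(z)^{-1}$ does not change the span of the Laurent coefficients. So by lemma \ref{lem:weight}(2), $\E_{<r}$ is spanned by forms that have a weight. By theorem \ref{thm:main}, so is $\A=\A_{\rm cusp}\oplus\bigcup_r\E_{<r}$.

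Thus $\A$ is graded and $\E_{<r}$ is a graded subspace. The space $\A_{\le-r}$ is also graded, because it is defined by the vanishing of certain components $f_x$. By theorem \ref{thm:main}(1), $\pr_r$ preserves weights.

\textbf{Step 2:} The weight of a residue. Let $Q$ be maximal and let $\varphi\in\A_Q^2$ be an eigenform with eigenvalues $\sigma$. Suppose that $\phi=\res_{Q,r}(\varphi)\neq0$. Let $m$ be the order of $c(\sigma,s\omega_Q)$ at $s=r$.

The coefficient of $z^{-1}$ in $u(z)^{-1}E(\varphi,(r+z)\omega_Q)$ differs from $E_{-1}(\varphi)$ by a combination of the $E_n(\varphi)$ with $n\le-2$. So $\pr_r$ sends it to $\phi$. By lemma \ref{lem:weight}(2), the weight of $\phi$ is $-1-m$.

\textbf{Step 3:} The same weight, read from the constant term. By theorem \ref{thm:main}(3),
\[
(\varphi,\beta_Q\phi)_Q=(\phi,\phi)>0 .
\]
Hence the component $\psi$ of $\beta_Q\phi$ in the $\sigma$-eigenspace is non-zero. Choose a cuspidal point $(P,\pi,\mu)$ of $M_Q$ at which $\psi$ has a non-zero component $p$, of degree $d$. This point determines $\sigma$, so the other eigencomponents of $\beta_Q\phi$ vanish at it. Therefore $\phi_x=p$ for $x=(P,\pi,\mu-r\omega_Q)$.

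By \eqref{eq:c}, the function $c(\sigma,s\omega_Q)$ has order $-m$ at $s=-r$. Lemma \ref{lem:weight}(1), applied to $\psi$, gives $m(x)=2d+\dim\fa_P^Q-m$. By \eqref{eq:weight}, the weight of $\phi$ is
\[
2d-m(x)+\dim\fa_P=1+m .
\]

\textbf{Step 4:} Conclusion. We have $-1-m=1+m$. So $m=-1$, which is (2), and $\phi$ has weight zero. By theorem \ref{thm:main}(4), these forms $\phi$ and the cuspforms span $\A^2$. This completes the induction, and (1) is \eqref{eq:weight} with $k=0$.

Finally, let $m$ be the order of $c(\sigma,s\omega_Q)$ at a pole of order $k$ of $E(\varphi,s\omega_Q)$. The leading coefficient has weight $-2k-m+1$ by lemma \ref{lem:weight}(2). If it is square-integrable, this weight is zero, so $m=1-2k$. This is (3).
\end{proof}

\begin{rem}\label{rem:leading}
Formula \eqref{eq:model} involves the rank-one factors $c_\alpha(\pi,\cdot)$ only through their leading Laurent terms. It computes the normalized components $u_x(\partial)f_x$ of a spanning set of forms on $G$ from those of the square-integrable forms on Levi subgroups. Square-integrability is the vanishing of certain of these components. By induction, the unramified residual spectrum and the order of every pole of every unramified series $E(\varphi,s\omega_Q)$ are determined by linear algebra from two inputs: those leading terms, and the action of the Weyl group on cuspforms.
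\end{rem}

\section{Computations for degenerate Eisenstein series}\label{sec:comp}

Let $G$ be split over $\mathbb{Q}$, let $P$ be maximal, and let $\varphi$ be induced from the constant function. We now use the parameter $s\varpi$ of \cite{H1}, so that $r=s\|\varpi\|$. Let $m_\ell(j)$ be the multiplicity of $V_\ell=\operatorname{Sym}^\ell(\CC^2)$ in $r_j$ under the principal $\mathfrak{sl}_2$ of the dual Levi subgroup. The Gindikin--Karpelevich product telescopes to
\[
c(s)=\prod_{j,\ell}\Bigl(\frac{\xi(js-\ell/2)}{\xi(js+\ell/2+1)}\Bigr)^{m_\ell(j)} .
\]
For $s>0$ put
\[
k=\sum_jm_{2js-2}(j),\qquad k'=\sum_jm_{2js}(j),
\]
where $m_\ell(j)=0$ unless $\ell$ is a non-negative integer. Since $\xi$ has no real zeros, $c(s)$ has a pole of order $k+k'$. According to \cite{H1}, the Eisenstein series has a pole of order $k$. Theorems \ref{thm:main} and \ref{thm:unram} give two conclusions:
\begin{itemize}
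\item the leading coefficient can be square-integrable only if $k=k'+1$;
\item unless $(k,k')=(1,0)$, the whole polar part lies in $\E_{<r}$.
\end{itemize}

\subsection{Type $A_n$}
Here $r_1$ is a sum of distinct $V_\ell$, with $\ell$ increasing in steps of two. So $(k,k')=(1,0)$ at the largest pole and $(1,1)$ at the others. At those other poles, the residue is not square-integrable and is a combination of Laurent coefficients of Eisenstein series nearer to the unitary axis. This agrees with \cite{HM}.

\subsection{Type $G_2$}
Let $P$ and $Q$ have the short and the long simple root, respectively, in their Levi subgroups. Then $\|\varpi_P\|=\sqrt3\,\|\varpi_Q\|$.

For $P$ we have $(r_1,r_2,r_3)=(V_1,V_0,V_1)$, so $(k,k')=(2,1)$ at $s=\frac12$. Both polar coefficients lie in $\E_{<r}$.

For $Q$ we have $(r_1,r_2)=(V_3,V_0)$, so $(k,k')=(1,0)$ at $s=\frac12$. The remaining poles of the two series have constant residues. So Langlands' non-constant residual form \cite[Appendix III]{L2} comes from this simple pole.

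\subsection{Type $E_8$}
For the parabolic subgroup $P_5$, the decompositions in \cite{H1} give
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|cccccccccc}
s&\frac12&\frac56&1&\frac76&\frac32&2&\frac52&\frac72&\frac92&\frac{11}2\\\hline
k&4&1&2&1&4&1&3&2&1&1\\
k'&3&1&2&1&3&1&2&1&1&0
\end{array}
\]
The leading coefficients at $s=\frac56,1,\frac76,2,\frac92$ are not square-integrable. At each of the first nine poles, every polar coefficient is a combination of Laurent coefficients of Eisenstein series nearer to the unitary axis.

\end{document}
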